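\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak{g}} \nc{\kg}{\mathfrak{k}} \nc{\hg}{\mathfrak{h}} \nc{\pg}{\mathfrak{p}}
\nc{\lgo}{\mathfrak{l}} \nc{\zg}{\mathfrak{z}} \nc{\sg}{\mathfrak{s}}
\nc{\sog}{\mathfrak{so}} \nc{\sug}{\mathfrak{su}} \nc{\spg}{\mathfrak{sp}}
\nc{\hca}{\mathcal{H}} \nc{\eca}{\mathcal{E}} \nc{\pca}{\mathcal{P}} \nc{\qca}{\mathcal{Q}}
\nc{\cca}{\mathcal{C}} \nc{\fca}{\mathcal{F}}
\nc{\SO}{\mathrm{SO}} \nc{\SU}{\mathrm{SU}} \nc{\Spe}{\mathrm{Sp}} \nc{\U}{\mathrm{U}}
\nc{\tO}{\mathsf{O}} \nc{\tS}{\mathsf{S}} \nc{\tW}{\mathsf{W}}
\nc{\kil}{\operatorname{B}} \nc{\ricci}{\operatorname{Rc}} \nc{\ad}{\operatorname{ad}}
\nc{\Ad}{\operatorname{Ad}} \nc{\tr}{\operatorname{tr}}
\nc{\unm}{\tfrac12} \nc{\unc}{\tfrac14}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
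\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Invariant Einstein metrics are rare]{Invariant Einstein metrics are rare among compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every compact simply connected homogeneous space is a torus bundle over a space $G/K$ with $N_G(K)/K$ finite, and each dimension $n$ contains only finitely many of the latter. We prove that the proportion of them admitting a $G$-invariant Einstein metric is $\exp(-n^{5/28+o(1)})$, even if any of the torus bundles over $G/K$ is allowed to supply the metric. Existence is therefore the exception in large dimensions, which answers a question of B\"ohm and Kerr. We also show that the known topological criteria detect almost none of the spaces on which an Einstein metric does exist.
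\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The existence problem for $G$-invariant Einstein metrics on a compact homogeneous space $M=G/K$ has been approached from two sides. Existence follows if the intermediate subalgebras $\kg\subset\hg\subset\ggo$ have enough topology, as measured by a graph \cite{WZ2,BWZ}, by B\"ohm's simplicial complex \cite{B1} or by Graev's nerve \cite{Gr}. In the opposite direction, Wang and Ziller \cite{WZ2} found the first spaces without invariant Einstein metrics, and B\"ohm \cite{B2} constructed infinitely many prime ones. None of these results says how a typical space behaves. B\"ohm and Kerr \cite[Introduction]{BK2} ask whether admitting an invariant Einstein metric is a strong or a weak condition, and point out that high dimensions may look very different from low ones.

The counts made so far mostly favor existence. Every compact simply connected homogeneous space of dimension at most $11$ has a homogeneous Einstein metric \cite{BK1}. Existence prevails among spaces with two isotropy summands when $G$ is classical \cite{DK}. Lauret and Will \cite{LW1} found an existence rate of about $75\%$ on a large class of aligned spaces $G_1\times G_2/K$ to which the topological criteria do not apply. Further Einstein metrics on aligned spaces are given in \cite{LW2,LW3,Si}.

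In this paper we determine the existence rate among all spaces of a given large dimension. As in \cite{BK1,BK2}, we use \emph{canonical presentations}: $G$ is compact, semisimple and simply connected, $K$ is closed and connected, and $\kg$ does not project onto any simple ideal of $\ggo$. Every homogeneous metric on a compact simply connected manifold is invariant under such a presentation. Two spaces are identified when their pairs $(\ggo,\kg)$ are isomorphic.

A given dimension may contain infinitely many spaces, but only because the center of $K$ can vary. If we enlarge this center to a maximal torus of the centralizer of $[K,K]$, we exhibit each space as a principal torus bundle over a unique space with $\dim N_G(K)=\dim K$. We therefore consider the finite sets
\begin{align*}
\hca_n&:=\{G/K:\ \dim G/K=n,\ \dim N_G(K)=\dim K\},\\
\eca_n&:=\{G/K\in\hca_n:\ G/K \mbox{ admits a $G$-invariant Einstein metric}\}.
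\end{align*}

\begin{theorem}\label{main}
The following holds as $n\to\infty$.
\begin{enumerate}[{\rm (i)}]
\item $|\hca_n|=n^{\frac{3}{28}n+o(n)}$ and
$$
\frac{|\eca_n|}{|\hca_n|}=\exp\left(-n^{\frac{5}{28}+o(1)}\right).
$$
\item The same estimate holds for the proportion of spaces $G/K\in\hca_n$ such that at least one torus bundle $G/K'$, $[K,K]\subset K'\subset K$, admits a $G$-invariant Einstein metric. Among the members of $\hca_n$ which are not products, this proportion is at most $\exp(-n^{5/28-o(1)})$.
\item The proportion of members of $\eca_n$ whose nerve or simplicial complex is non-contractible is at most $n^{-cn}$ for some constant $c>0$.
\end{enumerate}
\end{theorem}

Thus almost no compact homogeneous space of large dimension admits an invariant Einstein metric, and almost all of those which do are missed by the general existence theorems. The proof has three parts.
\begin{enumerate}[{\small $\bullet$}]
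\item \emph{A local obstruction} (Theorem \ref{nonex}). Suppose that a factor $\Spe(1)$ of $K$ is diagonally embedded in exactly two factors $\Spe(2)$ of $G$, and that the two complementary copies of $\Spe(1)$ are tied to the rest of the space through different factors of $K$. We call this a \emph{handle}. A single handle excludes every invariant Einstein metric, whatever the rest of $G/K$ is. As in \cite{LW1}, the last step is that a certain quartic polynomial has no real roots.
\item \emph{An existence theorem} (Theorem \ref{exist}) for a large class of spaces with arbitrarily many simple factors. It shows that no obstruction is of higher order of frequency than the handle.
\item \emph{A description of a typical space} (\S\ref{count-sec}). Most of its dimension comes from factors $\SO(8)$ of $G$, each of which receives four factors $\SU(2)$ of $K$.
\end{enumerate}

The exponents can be read as follows. A factor $\SO(8)$ adds $28$ dimensions and can be placed in about $n^4$ ways. There are about $n$ interchangeable such factors, so each dimension is worth a factor $n^{3/28}$. A handle adds $17$ dimensions and can be placed in about $n^2$ ways, so one expects $n^{2-51/28}=n^{5/28}$ handles. We make this rigorous in \S\ref{count-sec} and \S\ref{proof-sec}, following the strategy of the pattern theorems for self-avoiding walks \cite{Ke} and planar graphs \cite{MSW}.

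Theorem \ref{main} counts homogeneous spaces, not diffeomorphism types, and orders them by $\dim M$, as the classification results do. The ordering matters for the proof (see Remark \ref{order}).

\section{Preliminaries}\label{preli}

\subsection{Blocks and vertices}
Given a canonical presentation $M=G/K$, we write
$$
\ggo=\bigoplus_i\ggo_i,\qquad \kg=\zg\oplus\bigoplus_j\kg_j,
$$
where the $\ggo_i$ and $\kg_j$ are simple ideals and $\zg$ is the center of $\kg$. Let $\pi_i:\ggo\to\ggo_i$ be the projection, and set $\lgo_i:=\pi_i(\kg)$ and $n_i:=\dim\ggo_i-\dim\lgo_i$. We denote by $L_i\subset G_i$ the corresponding groups.

\begin{definition}
The ideals $\ggo_i$ are the \emph{blocks} of $M$ and the ideals $\kg_j$ are its \emph{vertices}. Block $i$ \emph{contains} vertex $j$ if $\pi_i(\kg_j)\ne0$, and in that case $ij$ is called a \emph{slot}. The \emph{degree} $\deg j$ is the number of blocks containing $j$. The \emph{type} of block $i$ is the isomorphism class of $(\ggo_i,\lgo_i)$, and $t_i$ is the number of vertices it contains.
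\end{definition}

The condition $\dim N_G(K)=\dim K$ says that $\zg$ is maximal abelian in the centralizer of $[\kg,\kg]$. In that case $\zg=\bigoplus\zg_i$, where $\zg_i$ is the center of $\lgo_i$. A member of $\hca:=\bigcup_{n\ge0}\hca_n$ is thus determined by the homomorphisms $\bigoplus_j\kg_j\to\ggo_i$, each taken up to automorphisms of $\ggo_i$. Conversely, any family of non-surjective homomorphisms such that all degrees are positive defines a member of $\hca$.

Such a space is a product if and only if the incidence graph of its blocks and vertices is disconnected. A member of $\hca_n$ has at most $n$ blocks. It also has at most $n$ vertices, since the isotropy representation of $\kg$ is faithful.

\subsection{Examples}
Only the eight types in Table \ref{types} will play a geometric role. All their vertices are isomorphic to $\sug(2)$. We note that, for these types,
\begin{equation}\label{chii}
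\chi_i:=19t_i-3n_i=28t_i-3(\dim\ggo_i-\dim\zg_i).
\end{equation}

\begin{table}[ht]
$$
\begin{array}{c|c|c|c|c}
\mbox{Name} & G_i/L_i & t_i & n_i & \chi_i\\ \hline\hline
\tO & \SO(8)/\SO(4)\times\SO(4) & 4 & 16 & 28\\
\tS & \Spe(2)/\Spe(1)\times\Spe(1) & 2 & 4 & 26\\
\tW & \Spe(3)/\Spe(1)^3 & 3 & 12 & 21\\
 & \SO(7)/\SO(4)\times\SO(3) & 3 & 12 & 21\\
 & \mathrm{G}_2/\SO(4) & 2 & 8 & 14\\
 & \SU(4)/\mathrm{S}(\U(2)\times\U(2)) & 2 & 8 & 14\\
 & \SU(4)/\SO(4) & 2 & 9 & 11\\
 & \SU(3)/\U(2) & 1 & 4 & 7\\ \hline\hline
\end{array}
$$
\caption{The frequent types. All but $\tW$ are irreducible symmetric spaces.}\label{types}
\end{table}

A block of type $\tO$ is determined by its set of four vertices. Indeed, the symmetries of the extended Dynkin diagram of $\sog(8)$ induce all permutations of the four ideals of $\lgo_i$, and every automorphism of $\sug(2)$ is inner.

The \emph{Killing constant} $a_{ij}$ of a slot is defined by $\kil_{\pi_i(\kg_j)}=a_{ij}\kil_{\ggo_i}|_{\pi_i(\kg_j)}$, where $\kil$ stands for the Killing form. It equals $\frac13$, $\frac23$ and $\frac12$ for the types $\tO$, $\tS$ and $\tW$, respectively.

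\subsection{Ricci curvature}\label{ric-sec}
Let $I$ be a set of blocks with types in Table \ref{types}, and assume that the center of $\lgo_i$ lies in $\kg$ for each $i\in I$. The intermediate subalgebra
$$
\hg:=\bigoplus_{i\in I}\lgo_i\oplus\bigoplus_{i\notin I}\ggo_i
$$
defines a fibration $F=H/K\to M\to\prod_{i\in I}G_i/L_i$. For $i\in I$, let $\ggo_i=\lgo_i\oplus\bigoplus_k\pg_i^k$ be the $\kil_{\ggo_i}$-orthogonal decomposition with each $\pg_i^k$ irreducible. For type $\tW$ there are three summands of dimension $4$. For the other types there is only one, and we drop the index $k$.

We consider the $G$-invariant metrics
\begin{equation}\label{metric}
g=g_F+\sum_{i\in I}\sum_k y_{ik}\,(-\kil_{\ggo_i})|_{\pg_i^k},\qquad y_{ik}>0,
\end{equation}
where $g_F$ is any $\Ad(K)$-invariant inner product on $\hg/\kg$. These are the metrics on bundles used in \cite{Je,DZ}; see \cite{LW1,LW3} for the aligned case.

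For each slot $ij$ with $i\in I$, let $Z_{ij}^1,Z_{ij}^2,Z_{ij}^3$ be the image under $\pi_i$ of a fixed $-\kil_{\kg_j}$-orthonormal basis of $\kg_j$. We also view these as vectors in $\hg/\kg$, and we set
$$
x_{ij}:=g(Z_{ij}^\alpha,Z_{ij}^\alpha),\qquad
b_{ij}^k:=-a_{ij}^2\tr\big(\ad Z_{ij}^\alpha|_{\pg_i^k}\big)^2,\qquad
u_{ij}:=\sum_k\frac{b_{ij}^k}{y_{ik}^2}.
$$
These numbers do not depend on $\alpha$, and $x_{ij}=0$ if and only if $\deg j=1$. Since $\sum_kb_{ij}^k=a_{ij}(1-a_{ij})$, we have $b_{ij}\le\unc$ for all symmetric types and $b_{ij}=\frac29$ for $\tO$ and $\tS$. For type $\tW$, we number vertices and summands so that $b_{ij}^k=\frac18$ if $k\neq j$ and $b_{ij}^j=0$.

\begin{proposition}\label{ric}
The Ricci tensor of a metric $g$ as in \eqref{metric} satisfies the following.
\begin{enumerate}[{\rm (i)}]
\item The subspaces $\pg_i^k$ and $\hg/\kg$ are pairwise $\ricci(g)$-orthogonal.
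\item On $\pg_i^k$, the Ricci operator is multiplication by
$$
\check r_{ik}-\frac{3}{2y_{ik}^2\dim\pg_i^k}\sum_jb_{ij}^kx_{ij},
$$
where $\check r_{ik}$ is the corresponding Ricci eigenvalue of the base.
\item For any $U\in\hg/\kg$,
$$
\ricci(g)(U,U)=\ricci(g_F)(U,U)+\unc\sum_{ij}u_{ij}\sum_\alpha g(Z_{ij}^\alpha,U)^2.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
The fibration is a Riemannian submersion with totally geodesic fibers, associated with the canonical connection of $G\to G/H$ (see \cite[9.80]{Be}). Its O'Neill tensor is $A_XY=\unm[X,Y]_\hg$ modulo $\kg$, which vanishes if $X$ and $Y$ lie in different summands. The trace form of $\pg_i^k$ is an invariant form on $\lgo_i$, and the center of $\lgo_i$ is zero in $\hg/\kg$. Hence, for a $g$-orthonormal basis $\{X_p\}$ of $\pg_i^k$,
$$
\sum_{p,q}A_{X_p}X_q\otimes A_{X_p}X_q=\frac{1}{4y_{ik}^2}\sum_jb_{ij}^k\sum_\alpha Z_{ij}^\alpha\otimes Z_{ij}^\alpha .
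$$
Parts (ii) and (iii), and the orthogonality of the different $\pg_i^k$, now follow from O'Neill's formulas \cite[9.36]{Be} and the irreducibility of $\pg_i^k$.

The remaining terms $\ricci(g)(\pg_i^k,\hg/\kg)$ are given by the codifferential of the curvature of the canonical connection. This is an $\Ad(H)$-equivariant map $\bigoplus\pg_i^k\to\hg$. It vanishes because no $\pg_i^k$ is equivalent to an ideal of $\hg$.
\end{proof}

For a symmetric type we have $\check r_i=\frac{1}{2y_i}$. The eigenvalue in part (ii) then equals $\unc$ if and only if
\begin{equation}\label{E1}
y_i(2-y_i)=\frac{6}{n_i}\sum_jb_{ij}x_{ij}.
\end{equation}

The following estimate requires no information at all on $g_F$.

\begin{lemma}\label{bochner}
If $ij$ is a slot with $i\in I$ and $\deg j\ge2$, then $\sum_\alpha\ricci(g_F)(Z_{ij}^\alpha,Z_{ij}^\alpha)\ge\frac34$.
\end{lemma}

\begin{proof}
We regard the $Z^\alpha:=Z_{ij}^\alpha$ as Killing fields on $F$. They form an orthonormal basis of the ideal $\sg=\pi_i(\kg_j)$ of $\hg$, so the function $\sum|Z^\alpha|^2$ is $H$-invariant, hence constant. Bochner's formula gives
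$$
\sum_\alpha\ricci(g_F)(Z^\alpha,Z^\alpha)=\sum_\alpha|\nabla Z^\alpha|^2.
$$
Let $N$ be the orbit through the origin of the subgroup generated by $\sg$. Since $x_{ij}>0$, it is locally isometric to $\SU(2)$ with the bi-invariant metric $x_{ij}(-\kil_\sg)$, whose Ricci tensor is $-\unc\kil_\sg$. Bochner's formula on $N$ therefore gives $\sum|\nabla^NZ^\alpha|^2=\frac34$. Finally, $|\nabla Z^\alpha|\ge|\nabla^NZ^\alpha|$, because $\nabla^N$ is the tangential part of $\nabla$.
\end{proof}

\section{Einstein metrics}\label{E-sec}

\subsection{Non-existence}

\begin{definition}
A \emph{handle} is a vertex of degree two such that both of its blocks have type $\tS$, and the two remaining vertices of these blocks are distinct and have degree at least two.
\end{definition}

This depends only on the pair $(\ggo,[\kg,\kg])$, since $\spg(1)\oplus\spg(1)$ has trivial centralizer in $\spg(2)$. In particular, a handle of $G/K$ is also a handle of every torus bundle $G/K'$ over it.

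\begin{theorem}\label{nonex}
A space $G/K$ with a handle admits no $G$-invariant Einstein metric.
\end{theorem}

\begin{example}
The spaces $M^{7s}=\Spe(2)^s/\Spe(1)^s$, in which $s\ge3$ blocks of type $\tS$ are arranged in a cycle, have no invariant Einstein metrics. Neither condition on the two remaining vertices can be dropped. The cycle with $s=2$ has an invariant Einstein metric by \cite{LW2}, and so does $M^{11}=\Spe(2)^2/\Spe(1)^3$ by \cite{BK1}.
\end{example}

\begin{proof}[Proof of Theorem \ref{nonex}]
Let $0$ be the handle and let $I=\{1,2\}$ be its blocks, where block $i$ contains the vertices $0$ and $i$. The ideal $\kg_0$ acts on $\pg_1$ and $\pg_2$ as on $\mathbb{H}$, whereas only trivial and adjoint representations of $\kg_0$ occur in $\hg$. Moreover, $\kg_1$ acts non-trivially on $\pg_1$ and trivially on $\pg_2$. Thus $\pg_1$ and $\pg_2$ have multiplicity one in the isotropy representation, and \emph{every} invariant metric $g$ is of the form \eqref{metric}.

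Assume that $g$ is Einstein. By Proposition \ref{ric}, (iii) and Lemma \ref{bochner}, its Einstein constant is positive, so we may scale it to be $\unc$. We have $Z_{20}^\alpha=-Z_{10}^\alpha$ in $\hg/\kg$, and hence $x:=x_{10}=x_{20}$. The same two results, applied to $U=Z_{ii}^\alpha$ and to $U=Z_{10}^\alpha$, give
$$
x_{11},\,x_{22}\ge1,\qquad x\ge1+\tfrac29\left(y_1^{-2}+y_2^{-2}\right)x^2.
$$
Say $y_1\ge y_2$, and write $x=1+s^2$ with $s>0$. Then $s^2\ge\frac49x^2y_1^{-2}$, that is,
$$
3(y_1-1)\ge 2s+\tfrac2s-3>0.
$$
On the other hand, equation \eqref{E1} reads $3y_1(2-y_1)=x+x_{11}$, so that $3(y_1-1)^2\le1-s^2$. We conclude that $(2s+\frac2s-3)^2\le3(1-s^2)$, or equivalently,
$$
p(s):=7s^4-12s^3+14s^2-12s+4\le0.
$$
This is impossible, since
$$
9p(s)=(s^2-9s+6)^2+s^2(62s^2-90s+33)
$$
and $45^2<62\cdot33$.
\end{proof}

\subsection{Existence}\label{ex-sec}
Assume now that every block of $M\in\hca$ has its type in Table \ref{types}, and let $I$ be the set of all blocks. The fiber $F$ is then locally the product of the spaces $\SU(2)^{\deg j}/\Delta\SU(2)$. We endow it with the normal metric defined by $z_{ij}(-\kil_{\pi_i(\kg_j)})$, where $z_{ij}>0$ for each slot with $\deg j\ge2$, and we set
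\begin{equation}\label{E2}
w_j=\sum_iz_{ij}.
\end{equation}
A tangent vector to $F$ is a family $U=(U_{ij})$, $U_{ij}\in\kg_j$, with $\sum_iz_{ij}U_{ij}=0$ for all $j$. In terms of the norms defined by $-\kil_{\kg_j}$,
$$
g(U,U)=\sum z_{ij}|U_{ij}|^2,\qquad x_{ij}=z_{ij}-\frac{z_{ij}^2}{w_j}.
$$

The Ricci tensor of a normal metric on $H/K$ is $-\unc\kil_\hg+\unm g(\mathrm{C}\cdot,\cdot)$, where $\mathrm C$ is the Casimir operator of the isotropy representation (see \cite{WZ1}). Here $\mathrm{C}=1/w_j$ on the $j$-th factor. It follows from Proposition \ref{ric}, (iii) that
$$
4\ricci(g)(U,U)=\sum\left(1+\frac{2z_{ij}}{w_j}+u_{ij}z_{ij}^2\right)|U_{ij}|^2.
$$
Consequently, $\ricci(g)=\unc g$ as soon as all the eigenvalues in Proposition \ref{ric}, (ii) equal $\unc$ and
\begin{equation}\label{E3}
q_{ij}(z_{ij})=0,\qquad\mbox{where}\quad q_{ij}(z):=u_{ij}z^2-\left(1-\frac{2}{w_j}\right)z+1,
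\end{equation}
for every slot with $\deg j\ge2$. We first solve these equations on a block of type $\tW$, treating the $w_j$ as parameters.

\begin{lemma}\label{W}
There is an integer $\theta\ge120$ with the following property. For $w_1,w_2,w_3\ge\theta$, the six equations attached to a block of type $\tW$ have a solution which depends continuously on $(w_1,w_2,w_3)$ and satisfies $y_k>0$ and $1\le z_j\le3$.
\end{lemma}

\begin{proof}
We omit the index $i$. The equations are
$$
\check r_k(y)-\frac{3}{64y_k^2}\sum_{j\ne k}\Big(z_j-\frac{z_j^2}{w_j}\Big)=\frac14,\qquad
u_jz_j^2-\Big(1-\frac2{w_j}\Big)z_j+1=0,
$$
where $u_j=\frac18\sum_{k\ne j}y_k^{-2}$. The standard metric on $\Spe(3)/\Spe(1)^3$ has Einstein constant $\frac7{16}$, so $y_k=1$, $z_j=2$ is a solution when all the $1/w_j$ vanish. Let $(\dot y,\dot z)$ lie in the kernel of the linearization at this point. Since $2u_jz_j=1$, the last three equations give $\dot u_j=0$ for all $j$, and so $\dot y=0$. The first three then give $\sum_{j\ne k}\dot z_j=0$ for all $k$, and so $\dot z=0$. The implicit function theorem, with parameters $1/w_j$, concludes the proof.
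\end{proof}

We fix $\theta$ for the rest of the paper. A vertex is called \emph{heavy} if its degree is at least $\theta$, and \emph{light} otherwise.

\begin{definition}\label{tame}
A space $M\in\hca$ is \emph{tame} if
\begin{enumerate}[(T1)]
\item every block has its type in Table \ref{types};
\item no block contains two light vertices;
\item for each light vertex, the blocks containing it have type $\tO$, with at most one exception, which has type $\tS$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{exist}
Every tame space admits an invariant Einstein metric.
\end{theorem}

\begin{proof}
We use the Poincar\'e--Miranda theorem: a continuous map $f$ from a box in $\mathbb{R}^N$ to $\mathbb{R}^N$ has a zero if, for each $k$, one has $f_k\ge0$ on the lower $k$-th face and $f_k\le0$ on the upper one.

For each vertex $j$ with $2\le\deg j\le6$, we choose a block of type $\tO$ containing it and call it the \emph{hub} of $j$. By (T2), the other three vertices of a hub are heavy.

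\smallskip\noindent
\emph{The box.} The unknowns are $y_i\in[y_i^-,2]$ for each symmetric block and $w_j\in[w_j^-,w^+]$ for each vertex of degree at least two. Here $w^+:=\theta+18\max_j\deg j$ and
$$
y_i^-:=\begin{cases}\frac43&\mbox{for type $\tS$},\\ \frac53&\mbox{for the hub of a vertex of degree $2$ or $3$},\\ \frac32&\mbox{otherwise},\end{cases}
\qquad
w_j^-:=\begin{cases}\theta&\mbox{for $j$ heavy},\\ 9&\mbox{for $j$ light}.\end{cases}
$$

We next define all the other variables as continuous functions on this box. Blocks of type $\tW$ contain only heavy vertices, and on them we use Lemma \ref{W}. On a symmetric block we have $u_{ij}\le\frac18$ and $1-\frac2{w_j}\ge\frac79$, which gives $q_{ij}(\frac{11}{6})<0$. Hence $q_{ij}$ has two roots
$$
1<z^-<\tfrac{11}6<z^+<1/u_{ij}.
$$

If $i$ is not the hub of $j$, we set $z_{ij}:=z^-$ and $x_{ij}:=z_{ij}-z_{ij}^2/w_j$. By \eqref{E3},
\begin{equation}\label{x1}
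0<x_{ij}=\tfrac{z_{ij}}{2}\left(3-z_{ij}+u_{ij}z_{ij}^2\right)\le\tfrac{22}{15},
\end{equation}
since $\frac z2(3-z+\frac{z^2}{8})$ is increasing and its value at $\frac{11}6$ is $\frac{5027}{3456}<\frac{22}{15}$. If in addition $j$ is heavy, then $w_j\ge120$ and $q_{ij}(\frac65)\le0$, so
\begin{equation}\label{x2}
x_{ij}\le z_{ij}\le\tfrac65.
\end{equation}

If $i$ is the hub of $j$, we set
$$
z_{ij}:=z^+,\qquad \sigma_j:=\sum_{i'\ne i}z_{i'j}\le\tfrac{11}{6}(\deg j-1),\qquad x_{ij}:=\frac{z_{ij}\sigma_j}{z_{ij}+\sigma_j}.
$$
This agrees with $z_{ij}-z_{ij}^2/w_j$ whenever \eqref{E2} holds. Finally, $x_{ij}:=0$ if $\deg j=1$.

It remains to solve \eqref{E1} and \eqref{E2}, that is, to find a common zero of
$$
f_i:=y_i(2-y_i)-\frac6{n_i}\sum_jb_{ij}x_{ij},\qquad \tilde f_j:=\sum_iz_{ij}-w_j.
$$

\smallskip\noindent
\emph{Upper faces.} Clearly $f_i\le0$ at $y_i=2$. On a hub we have $u_{ij}\ge\frac1{18}$, so $z_{ij}\le18$ for every slot, and $\tilde f_j\le0$ at $w_j=w^+$.

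\smallskip\noindent
\emph{The faces $y_i=y_i^-$.} We use \eqref{x1}, \eqref{x2} and (T2).
\begin{enumerate}[{\small $\bullet$}]
\item For type $\tS$, $f_i\ge\frac89-\frac13(\frac{22}{15}+\frac65)=0$.
\item For any other symmetric block which is not a hub, Table \ref{types} gives $n_i\ge4t_i$. Thus $f_i\ge\frac34-\frac38\cdot\frac{22}{15}>0$.
\item For the hub of a vertex $j$ of degree $2$ or $3$, we have $z_{ij}\le\frac{25}2$ and $\sigma_j\le\frac{11}3$. Thus $x_{ij}\le\frac{275}{97}<3$ and $f_i\ge\frac59-\frac1{12}(3+\frac{18}5)>0$.
\item For the hub of a vertex $j$ of degree $4$, $5$ or $6$, we have $x_{ij}\le\unc(z_{ij}+\sigma_j)\le\unc(\frac{81}8+\frac{55}6)<5$. Thus $f_i\ge\frac34-\frac1{12}(5+\frac{18}5)>0$.
\end{enumerate}

\smallskip\noindent
\emph{The faces $w_j=w_j^-$.} Recall that $z_{ij}\ge1$ for every slot. This gives $\tilde f_j\ge0$ if $j$ is heavy. If $j$ is light, then $w_j=9$ and there are three cases.
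\begin{enumerate}[{\small $\bullet$}]
\item If $\deg j\ge7$, then $\tilde f_j\ge0$, because \eqref{E3} implies $z_{ij}\ge\frac97$.
\item If $\deg j=2,3$, the hub has $u_{ij}\le\frac2{25}$. Then $q_{ij}(8)<0$, so $z^+>8$ and $\tilde f_j>0$.
\item If $\deg j=4,5,6$, the hub has $u_{ij}\le\frac8{81}$. Then $q_{ij}(6)<0$, so $z^+>6$ and $\tilde f_j>0$.
\end{enumerate}
The Poincar\'e--Miranda theorem therefore provides an invariant metric with $\ricci(g)=\unc g$.
\end{proof}

\section{Counting homogeneous spaces}\label{count-sec}

\subsection{Pieces}
Let $I$ be a set of blocks of $M\in\hca$. Projecting $\kg$ to $\bigoplus_{i\notin I}\ggo_i$ defines a space $M\setminus I\in\hca$, which we say is obtained by \emph{deleting} $I$. A vertex contained in some block of $I$ is \emph{private} if all its blocks are in $I$, and it is a \emph{foot} otherwise. For $I\neq\emptyset$, the \emph{piece} $P$ defined by $I$ is the isomorphism class of $\bigoplus_{i\in I}\ggo_i$ together with the projection of $\kg$ and the set of private vertices.

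We denote by $m(P)$ the number of feet, and we define the \emph{dimension} and the \emph{excess} of $P$ by
\begin{align*}
D(P)&:=\dim M-\dim(M\setminus I)=\sum_{i\in I}(\dim\ggo_i-\dim\zg_i)-\sum_{j\ \mathrm{private}}\dim\kg_j,\\
\chi(P)&:=28m(P)-3D(P).
\end{align*}
To recover $M$ from $M\setminus I$ and $P$, one has to identify each foot with a vertex of $M\setminus I$, up to inner automorphisms. A simple Lie algebra has at most six outer automorphisms, so there are at most $(6n)^{m(P)}$ ways of doing this, where $n=\dim M$.

If all the blocks in $I$ have types in Table \ref{types}, then $m(P)\le\sum_{i\in I}t_i-\sum_{j\ \mathrm{private}}\deg j$, and \eqref{chii} gives
\begin{equation}\label{excess}
\chi(P)\le\sum_{i\in I}\chi_i-\sum_{j\ \mathrm{private}}(28\deg j-9).
\end{equation}

The comparison of degrees in the next proof goes back to Friedlander and Halperin \cite{FH}.

\begin{lemma}\label{single}
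For pieces $P$ consisting of a single block, the following holds.
\begin{enumerate}[{\rm (i)}]
\item If $\chi(P)\ge6$, then the type of the block is in Table \ref{types}.
\item There are $O(2^D)$ such pieces of dimension $D$, and each of them has $O(\sqrt D)$ feet.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $t=t_i$ and $m=m(P)\le t$. Since $D=n_i+\sum_{j\ \mathrm{foot}}\dim\kg_j\ge n_i+3m$, we have
\begin{equation}\label{chi1}
\chi(P)\le19m-3n_i.
\end{equation}
Also, $\dim\ggo_i\le\unm n_i(n_i+1)$, because $G_i$ acts almost effectively by isometries on $G_i/L_i$.

Let $d_1\le d_2\le\cdots$ be the \emph{even} degrees among the basic invariant polynomials of $\ggo_i$. We claim that there are at least $t$ of them and that
\begin{equation}\label{hall}
n_i\ge2\sum_{k=1}^t(d_k-2).
\end{equation}
Let $\phi_1,\dots,\phi_\rho$ be basic invariants of $\lgo_i$. Exactly $t$ of them are quadratic, and $\dim\lgo_i=\sum(2\deg\phi_k-1)$. The analogous formula holds for $\ggo_i$.

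The basic invariants $\psi$ of $\ggo_i$ restrict to polynomials in the $\phi_k$. Their only common zero in $\mathbb{C}^\rho$ is the origin, as one sees on a complex Cartan subalgebra of $\lgo_i$. Hence, for any set $\Phi$ of the variables $\phi_k$, at least $|\Phi|$ of the $\psi$ contain a monomial in the variables of $\Phi$ alone.

Say that $\psi$ \emph{fits} $\phi_k$ if $\deg\psi\ge\deg\phi_k$ and, in case $\phi_k$ is quadratic, $\deg\psi$ is even. A polynomial $\psi$ containing such a monomial fits some member of $\Phi$: either the monomial involves a non-quadratic variable, or its degree is even. By Hall's marriage theorem, distinct $\psi$ can be chosen to fit the distinct $\phi_k$. Subtracting the two dimension formulas proves the claim.

\smallskip\noindent
(i) The table of degrees shows that $d_2\ge4$, that $d_k\ge2k-2$ for all $k$, and that $d_3\ge6$ unless $\ggo_i=\sog(8)$. If $\ggo_i\ne\sog(8)$, then \eqref{hall} gives $n_i\ge12$ for $t=3$, $n_i\ge20$ for $t=4$, and $n_i\ge16t-48$ for $t\ge5$.

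If $\ggo_i=\sog(8)$, then either $t=4$ and the type is $\tO$, or $t\le3$. For $t=3$ we again have $n_i\ge12$. Indeed, the only Lie algebra of rank at most $4$ with three simple ideals and dimension greater than $16$ is the sum of the exceptional algebra of rank two and two copies of $\sug(2)$, and it has no faithful $8$-dimensional representation.

Assume that $\chi(P)\ge6$ and that the type is not $\tO$. By \eqref{chi1} and the above bounds, only two cases remain.
\begin{enumerate}[{\small $\bullet$}]
\item $m=1$ and $n_i\le4$. Then $\dim\ggo_i\le10$, and $G_i/L_i$ is $\SU(3)/\U(2)$ or has type $\tS$.
\item $m=t\in\{2,3,4\}$. Then $D=\dim\ggo_i-\dim\zg_i$ is at least $t$ plus the number of roots of $\ggo_i$. So this number is at most $14$, $23$ or $31$, respectively. As $\ggo_i$ has at least $t$ even degrees, it is of type $B_2$, $G_2$ or $A_3$ if $t=2$, of type $B_3$ or $C_3$ if $t=3$, and of type $D_4$ if $t=4$. Except for $A_3$, the subalgebra is $\sug(2)^t$ of maximal rank, which is unique up to conjugation. For $A_3$, it is given by one of the two faithful $4$-dimensional representations of $\sug(2)\oplus\sug(2)$.
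\end{enumerate}
All these types are in Table \ref{types}.

\smallskip\noindent
(ii) Inequality \eqref{hall} gives $t=O(\sqrt D)$. The exceptional Lie algebras contribute finitely many pieces. So let $\ggo_i$ be $\sog(N)$, $\sug(N)$ or $\spg(N)$, where necessarily $N=O(D)$.

The type is determined by the representation of $[\lgo_i,\lgo_i]$ on $\mathbb{R}^N$, $\mathbb{C}^N$ or $\mathbb{H}^N$. If this representation has $s$ irreducible constituents, then the off-diagonal matrix blocks give $\binom s2\le\dim\ggo_i-\dim[\lgo_i,\lgo_i]\le D+N$. Thus $s=O(\sqrt D)$.

Each constituent is determined by the highest weight $\sum p_k\omega_k$ of a complex irreducible representation of dimension at most $2N$. Weyl's formula gives $\prod(p_k+1)\le2N$, so at most $\log_2(2N)$ of the $p_k$ are nonzero. This leaves $e^{O(\log^2D)}$ possibilities for each constituent. There are $e^{O(\sqrt D\log D)}$ choices for the simple ideals and for the set of feet. The number of pieces is therefore $e^{O(\sqrt D\log^2D)}$.
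\end{proof}

Let $\pca$ be the set of all one-block pieces, together with the finitely many pieces formed by at most $2\theta$ blocks with types in Table \ref{types}. There is a constant $C$ such that, if $\qca\subset\pca$ consists of pieces with $\chi\le\chi_0$, where $\chi_0\ge0$, then
\begin{equation}\label{sum}
\sum_{P\in\qca}(6n)^{m(P)}\,n^{(-\frac3{28}+\delta)D(P)}\le Cn^{\frac{\chi_0}{28}+C\delta}
\end{equation}
for all $0\le\delta\le\frac1{100}$ and all large $n$. Indeed, the general term is $6^mn^{\chi/28+\delta D}$. By Lemma \ref{single}, (ii), all but finitely many pieces have $m\le D/28$, hence $\chi\le-2D$, and the sum of their terms is bounded.

\begin{lemma}\label{peel}
Every $M\in\hca$ can be reduced to a tame space, possibly a point, by successively deleting pieces $P\in\pca$ with $\chi(P)\le5$.
\end{lemma}

\begin{proof}
It suffices to find one such piece when $M$ is not tame. If (T1) fails, we use Lemma \ref{single}, (i). So assume that (T1) holds.

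If a block contains two light vertices $j,j'$, let $I$ be the set of blocks containing $j$ or $j'$. Then $|I|\le\deg j+\deg j'-1$, and \eqref{excess} gives $\chi\le-28+18<0$.

If (T3) fails at $j$, let $I$ be the set of blocks containing $j$. Table \ref{types} shows that $\sum_{i\in I}(28-\chi_i)\ge4$, and \eqref{excess} gives $\chi\le9-4=5$.
\end{proof}

\begin{lemma}\label{code}
Let $M_0\in\hca$, and let $\qca$ be a set of pieces with weights $0<\xi_P\le\unm$. For each $M\in\hca_n$ which can be reduced to $M_0$ by successive deletions of pieces in $\qca$, fix one such reduction, and let $\xi(M)$ be the product of the weights of its pieces. Then
$$
\sum_M\xi(M)\le\exp\Big(2\sum_{P\in\qca}(6n)^{m(P)}\xi_P\Big).
$$
\end{lemma}

\begin{proof}
We fix a model of each piece. We also number the vertices of $M_0$ and the private vertices of each model, and identify all vertices with standard Lie algebras. An \emph{instruction} consists of a piece $P\in\qca$ and, for each of its feet, a number in $\{1,\dots,n\}$ and an outer automorphism. There are at most $(6n)^{m(P)}$ instructions for each $P$. We fix a total order on the set of instructions.

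We now rebuild $M$ from $M_0$. Call a deleted piece \emph{available} if it has not yet been attached and all its feet are already numbered. The way in which it is attached in $M$ is then described by an instruction. Among the pieces not yet attached, the one that was deleted last is always available. At each step we attach an available piece with least instruction, and we give the next unused numbers to its private vertices.

The multiset of instructions used in this process determines $M$. Indeed, the instruction executed at each step is the least of the remaining ones that involve only numbers already in use. Summing over all multisets, we obtain the bound $\prod_P(1-\xi_P)^{-(6n)^{m(P)}}$. It only remains to note that $(1-\xi)^{-1}\le e^{2\xi}$ for $0\le\xi\le\unm$.
\end{proof}

\subsection{Typical spaces}

\begin{lemma}\label{many}
$\hca_n$ contains at least $n^{\frac3{28}n-o(n)}$ tame spaces which are not products.
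\end{lemma}

\begin{proof}
Arrange $r=\lfloor n/\log n\rfloor$ vertices $\sug(2)$ in a cycle, and place $\theta$ blocks of type $\tO$ on every four consecutive ones. Blocks of types $\tS$ and $\tW$ add $10$ and $21$ to the dimension. By adding a bounded number of them, we obtain a space whose dimension is $O(r)$ and is congruent to $n$ modulo $28$.

We reach dimension $n$ by adding $v=\frac n{28}-O(r)$ blocks of type $\tO$ on distinct sets of four vertices. The number of choices is at least $\big(\binom r4/v\big)^v=n^{\frac3{28}n-o(n)}$. Each isomorphism class is obtained at most $r!=e^{O(n)}$ times. All these spaces are tame, since all their vertices are heavy, and their incidence graphs are connected.
\end{proof}

Let $M\in\hca_n$. A \emph{quadruple} is a set of four heavy vertices isomorphic to $\sug(2)$. We denote by $\mu$ the multiset of quadruples in which each one is counted once for every block of type $\tO$ placed on it, and by $|\mu|$ its total size. Let $\Gamma$ be the group of permutations of the vertices induced by automorphisms of $(\ggo,\kg)$. It preserves $\mu$.

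A \emph{skeleton} of $M$ is a space obtained by deleting blocks of type $\tO$ placed on quadruples, in such a way that all heavy vertices remain heavy and no component of the incidence graph becomes disconnected. Note that $M$ is determined by $\mu$ and any skeleton.

\begin{definition}
Let $0<\delta\le\frac1{100}$ and $\epsilon:=\delta/200$. A space $M\in\hca_n$ is \emph{$\delta$-typical} if
\begin{enumerate}[(a)]
\item it has a skeleton of dimension at most $\epsilon n$;
\item $\Gamma$ has at least $n^{1-\delta}$ orbits of heavy vertices isomorphic to $\sug(2)$;
\item $\Gamma$ has at least $n/50$ orbits on the support of $\mu$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{typ}
One has $|\hca_n|\le n^{\frac3{28}n}e^{O(n)}$. Moreover, for each $\delta$ there is $\eta>0$ such that, for $n$ large, at most $n^{(\frac3{28}-\eta)n}$ members of $\hca_n$ are not $\delta$-typical.
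\end{proposition}

\begin{proof}
We reduce each $M\in\hca_n$ to a point by deleting one block at a time. Let $P_0$ be the block of type $\tO$ with four feet, and let $\nu(M)$ be the total dimension of the deleted pieces other than $P_0$. By Lemma \ref{single}, (i) and \eqref{excess}, these other pieces have $\chi\le26$.

Fix $0<\delta_0\le\frac1{100}$ with $C\delta_0\le\frac1{14}$. We give $P_0$ the weight $n^{-3}$, and any other one-block piece the weight $n^{(-\frac3{28}+\delta_0)D}$. Lemma \ref{code} and \eqref{sum} yield
\begin{equation}\label{nu}
\sum_{M\in\hca_n}n^{\delta_0\nu(M)}\le n^{\frac3{28}n}e^{O(n)}.
\end{equation}
This proves the first assertion. We now estimate the number of spaces that fail each of the three conditions.

\smallskip\noindent
\emph{Condition} (a). Every vertex is private in one of the deleted pieces. Hence the blocks of the pieces other than $P_0$ contain all the vertices and form a space of dimension $\nu=\nu(M)$. In particular, there are at most $\nu$ vertices. We put back at most $\theta\nu$ blocks so that each vertex $j$ has degree at least $\min(\deg j,\theta)$, and at most $\nu$ more to reconnect the components. The result is a skeleton of dimension at most $(28\theta+29)\nu$. So if (a) fails, then $\nu>\epsilon n/(28\theta+29)$, and \eqref{nu} gives the required bound.

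From now on we assume (a), which implies
\begin{equation}\label{mass}
|\mu|\le v:=\left(\tfrac1{28}+\epsilon\right)n.
\end{equation}
By the first assertion, there are at most $n^{2\epsilon n}$ choices for a skeleton of dimension at most $\epsilon n$ together with a permutation $\gamma$ of its vertices. We fix such a choice and count the possibilities for $\mu$ when $\gamma\in\Gamma$.

In that case $\mu$ is a sum of cycles of $\gamma$ acting on quadruples. For $0<\xi\le\unm$, the number of multisets of size at most $v'$ that can be built from $N_1$ given fixed quadruples and from cycles of length at least two is at most
\begin{equation}\label{cyc}
\xi^{-v'}\prod_{\text{cycles }\kappa}\big(1-\xi^{|\kappa|}\big)^{-1}\le\xi^{-v'}\exp\left(2N_1\xi+2n^4\xi^2\right).
\end{equation}

\smallskip\noindent
\emph{Condition} (b). The number of orbits is the average number of fixed points. So if (b) fails, some $\gamma\in\Gamma$ fixes fewer than $n^{1-\delta}$ heavy vertices isomorphic to $\sug(2)$. A quadruple which is fixed by $\gamma$, but not pointwise, is determined by three of its elements. Hence $\gamma$ fixes $N_1\le n^{4-4\delta}+n^3$ quadruples.

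Taking $\xi=n^{-3+\delta}$ in \eqref{cyc}, we find at most $n^{(3-\delta)v}e^{O(n)}$ possibilities for $\mu$. This suffices, since
$$
2\epsilon+(3-\delta)\left(\tfrac1{28}+\epsilon\right)\le\tfrac3{28}-\tfrac\delta{28}+\tfrac\delta{40}.
$$

\smallskip\noindent
\emph{Condition} (c). If (c) fails, some $\gamma\in\Gamma$ fixes only $s\le n/50$ members of the support of $\mu$. These can be chosen in at most $n^{4s}/s!\le n^{3s}e^n$ ways. We remove one copy of each from $\mu$ and apply \eqref{cyc} with $N_1=s$, $v'=v-s$ and $\xi=n^{-3/2}$. This gives at most $n^{\frac32(v+s)}e^{O(n)}$ possibilities for $\mu$. This suffices too, since
$$
2\epsilon+\tfrac32\left(\tfrac1{28}+\epsilon+\tfrac1{50}\right)<\tfrac1{10}<\tfrac3{28}.\qedhere
$$
\end{proof}

\section{The class $\eca_n$}\label{proof-sec}

We prove Theorem \ref{main} in this section. The formula for $|\hca_n|$ follows from Lemma \ref{many} and Proposition \ref{typ}. Throughout, $0<\delta\le\frac1{100}$ is fixed, $\eta$ is given by Proposition \ref{typ}, typical means $\delta$-typical, and $n$ is large.

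\subsection{Almost every space has a handle}\label{upper}
Let $\cca_n$ be either $\hca_n$ or the set of its members which are not products, and let $\fca_n\subset\cca_n$ consist of the spaces with no handle. By Theorem \ref{nonex}, the upper bounds in parts (i) and (ii) of Theorem \ref{main} follow from the next result by letting $\delta\to0$.

\begin{proposition}\label{up}
Let $k$ be the largest multiple of $28$ not exceeding $n^{\frac5{28}-3\delta}$. Then $|\fca_n|\le e^{-k}|\cca_n|$.
\end{proposition}

\begin{proof}
By Lemma \ref{many}, we may assume that $|\fca_n|\ge n^{(\frac3{28}-\frac\eta2)n}$. At least half of the members of $\fca_n$ are then typical. We will trade $l:=\frac{17}{28}k$ blocks of type $\tO$ for $k$ handles. Set $n':=n-28l=n-17k$.

\smallskip\noindent
\emph{Deleting blocks.} Let $M\in\fca_n$ be typical, with a skeleton as in (a). The skeleton has at most $\epsilon n$ blocks. By (c), we can therefore find $\lceil n/100\rceil$ blocks outside the skeleton whose quadruples lie in distinct $\Gamma$-orbits. If $I$ consists of $l$ of these blocks, then $M\setminus I\in\fca_{n'}$. Indeed, the deletion preserves connectedness, keeps heavy vertices heavy and does not touch the blocks of any light vertex, so it creates no handle.

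The pairs $(M,I)$ obtained in this way are pairwise non-isomorphic. Each of them is determined by $M\setminus I$ and a set of $l$ quadruples. Hence
$$
|\fca_{n'}|\binom{n^4}{l}\ge\unm|\fca_n|\binom{\lceil n/100\rceil}{l},\qquad\mbox{and so}\qquad
|\fca_{n'}|\ge\unm|\fca_n|\,(300n^3)^{-l}.
$$
In particular, at least half of the members of $\fca_{n'}$ are typical.

\smallskip\noindent
\emph{Attaching handles.} Let $M'\in\fca_{n'}$ be typical. By (b), we can fix at least $\unm n^{1-\delta}$ heavy vertices isomorphic to $\sug(2)$ that lie in distinct orbits. The number of sets of $k$ disjoint pairs of these vertices is at least
$$
\frac{(\unc n^{1-\delta})^{2k}}{2^kk!}\ge\left(\frac{n^{2-2\delta}}{32k}\right)^k.
$$
Given such a set, for each pair $\{j,j'\}$ in it we add a new vertex $j_0$ and two blocks of type $\tS$, placed on $\{j_0,j\}$ and $\{j_0,j'\}$. Each pair adds $10+10-3=17$ to the dimension, so we obtain a space in $\cca_n$. Its handles are exactly the $k$ new vertices.

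An isomorphism between two spaces built in this way must therefore induce an isomorphism between the original spaces that matches the chosen pairs. Since the fixed vertices lie in distinct orbits, all the spaces we have built are different. Thus
$$
|\cca_n|\ge\unc|\fca_n|\,(300n^3)^{-\frac{17}{28}k}\left(\frac{n^{2-2\delta}}{32k}\right)^k
\ge\unc|\fca_n|\left(\frac{n^{\frac5{28}-2\delta}}{10^4k}\right)^k\ge e^k|\fca_n|,
$$
concluding the proof.
\end{proof}

\subsection{The exponent $5/28$ is sharp}
The lower bounds in parts (i) and (ii) of Theorem \ref{main} follow from the next result by letting $\delta\to0$. The constant $C$ is the one in \eqref{sum}, which does not depend on $\delta$.

\begin{proposition}
$|\hca_n|\le n^6\exp\big(2Cn^{\frac5{28}+C\delta}\big)\,|\eca_n|$.
\end{proposition}

\begin{proof}
Let $\tau_k$ be the number of tame spaces in $\hca_k$, and set $\zeta:=n^{-\frac3{28}+\delta}$. We apply Lemmas \ref{peel} and \ref{code} with weights $\xi_P=\zeta^{D(P)}$, and \eqref{sum} with $\chi_0=5$. This gives
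\begin{equation}\label{low}
|\hca_n|\le\exp\big(2Cn^{\frac5{28}+C\delta}\big)\sum_k\tau_k\,\zeta^{k-n},
\end{equation}
where $k\le n$ runs over the dimensions of the tame spaces reached. No piece has dimension $1$ or $3$, since $n_i\le3$ forces $G_i/L_i=S^2$. Hence $n-k\ne1,3$ for every such $k$. It suffices to show that each term of the sum is at most $n^4|\eca_n|$.

If $k<n/2$, then Proposition \ref{typ}, Lemma \ref{many} and Theorem \ref{exist} give
$$
\tau_k\zeta^{k-n}\le n^{(\frac3{28}-\frac\delta2)n}e^{O(n)}\le\tau_n\le|\eca_n|.
$$

Let now $n/2\le k\le n$. By Lemma \ref{many} and Proposition \ref{typ}, at least half of the tame spaces in $\hca_k$ are typical. In each of them we fix $\lceil k^{1-\delta}\rceil$ heavy vertices isomorphic to $\sug(2)$ that lie in distinct orbits. Adding a block of type $\tO$ on any four of these vertices preserves tameness. The resulting spaces, with the new block marked, are pairwise non-isomorphic, and a space in $\hca_{k+28}$ has at most $k+28$ blocks. Therefore
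$$
\tau_{k+28}\ge\frac{\tau_k}{2(k+28)}\binom{\lceil k^{1-\delta}\rceil}{4}\ge k^{3-5\delta}\tau_k\ge\zeta^{-28}\tau_k.
$$
By iteration, we reach $k'\in[k,n]$ such that $n-k'\le31$, $n-k'\ne1,3$ and
$$
\tau_k\zeta^{k-n}\le\tau_{k'}\zeta^{k'-n}\le n^4\tau_{k'}.
$$
Some product $N$ of copies of $S^2$ and $\SU(3)/\SO(3)$ has dimension $n-k'$. By Theorem \ref{exist}, the map $M\mapsto M\times N$ sends the tame spaces of $\hca_{k'}$ into $\eca_n$, and it is injective. Thus $\tau_{k'}\le|\eca_n|$, as was to be shown.
\end{proof}

\subsection{The topological criteria}
For $M\in\hca$, the nerve and the simplicial complex coincide with the complex of flags in the finite set of intermediate subalgebras $\kg\subsetneq\hg\subsetneq\ggo$ (see \cite[Introduction]{BK2}). We know that $|\eca_n|\ge n^{\frac3{28}n-o(n)}$. So part (iii) of Theorem \ref{main} follows from Proposition \ref{typ} and the next result.

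\begin{proposition}
The simplicial complex of a typical space is contractible.
\end{proposition}

\begin{proof}
By (c) and \eqref{mass}, the support of $\mu$ has more than $|\mu|/2$ elements. Hence some quadruple carries exactly one block of type $\tO$, say $i$. Let $j$ be one of its vertices. Since $\deg j\ge2$, the sum $\kg':=\kg+\pi_i(\kg_j)$ is an intermediate subalgebra.

Let $\hg$ be any intermediate subalgebra. We claim that the subalgebra $\hg\vee\kg'$ generated by $\hg$ and $\kg'$ is proper. Note that $\kg'$ and $\kg$ have the same projections to $\ggo_i$ and to $\ggo':=\bigoplus_{i'\ne i}\ggo_{i'}$. So if $\hg\vee\kg'=\ggo$, then $\hg$ projects onto both $\ggo_i$ and $\ggo'$. Being proper, $\hg$ is then the graph of a surjective homomorphism $\ggo'\to\ggo_i$, which factors through an isomorphism $\ggo_{i'}\to\ggo_i$. As $\kg\subset\hg$, this makes $i'$ a second block of type $\tO$ on the same quadruple, a contradiction.

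The map $\hg\mapsto\hg\vee\kg'$ is order preserving and satisfies $\hg\subset\hg\vee\kg'\supset\kg'$. The complex is therefore contractible by \cite[\S1.5]{Qu}.
\end{proof}

\begin{remark}\label{order}
The upper bound also holds if one counts instead the canonical presentations of dimension $n$ with $K$ semisimple, that is, those with $b_2(M)=0$. Removing the centers $\zg_i$ can only increase the dimension of a piece, and the spaces in Lemma \ref{many} have semisimple isotropy. So the proofs of Propositions \ref{typ} and \ref{up} apply unchanged.

On the other hand, we make no claim for spaces ordered by $\dim G$. A handle would then cost $20$ dimensions instead of $17$, its excess would be $-4$, and the argument in \S\ref{upper} would give nothing.
\end{remark}

\begin{thebibliography}{MSW}

\bibitem[Be]{Be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[B1]{B1} C. B\"ohm, Homogeneous Einstein metrics and simplicial complexes, \emph{J. Differential Geom.} 67 (2004), 79--165.

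\bibitem[B2]{B2} C. B\"ohm, Non-existence of homogeneous Einstein metrics, \emph{Comment. Math. Helv.} 80 (2005), 123--146.

\bibitem[BK1]{BK1} C. B\"ohm, M. Kerr, Low-dimensional homogeneous Einstein manifolds, \emph{Trans. Amer. Math. Soc.} 358 (2006), 1455--1468.

\bibitem[BK2]{BK2} C. B\"ohm, M. Kerr, Homogeneous Einstein metrics and butterflies, arXiv:2107.06609.

\bibitem[BWZ]{BWZ} C. B\"ohm, M. Wang, W. Ziller, A variational approach for compact homogeneous Einstein manifolds, \emph{Geom. Funct. Anal.} 14 (2004), 681--733.

\bibitem[DZ]{DZ} J. D'Atri, W. Ziller, Naturally reductive metrics and Einstein metrics on compact Lie groups, \emph{Mem. Amer. Math. Soc.} 215 (1979).

\bibitem[DK]{DK} W. Dickinson, M. Kerr, The geometry of compact homogeneous spaces with two isotropy summands, \emph{Ann. Global Anal. Geom.} 34 (2008), 329--350.

\bibitem[FH]{FH} J. Friedlander, S. Halperin, An arithmetic characterization of the rational homotopy groups of certain spaces, \emph{Invent. Math.} 53 (1979), 117--133.

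\bibitem[G]{Gr} M. M. Graev, The existence of invariant Einstein metrics on a compact homogeneous space, \emph{Trans. Moscow Math. Soc.} 73 (2012), 1--28.

\bibitem[J]{Je} G. Jensen, Einstein metrics on principal fibre bundles, \emph{J. Differential Geom.} 8 (1973), 599--614.

\bibitem[K]{Ke} H. Kesten, On the number of self-avoiding walks, \emph{J. Math. Phys.} 4 (1963), 960--969.

\bibitem[LW1]{LW1} J. Lauret, C. Will, Einstein metrics on aligned homogeneous spaces with two factors, arXiv:2408.00456.

\bibitem[LW2]{LW2} J. Lauret, C. Will, Einstein metrics on homogeneous spaces $H\times H/\Delta K$, arXiv:2402.13407.

\bibitem[LW3]{LW3} J. Lauret, C. Will, Ricci curvature and Einstein metrics on aligned homogeneous spaces, arXiv:2410.13058.

\bibitem[MSW]{MSW} C. McDiarmid, A. Steger, D. Welsh, Random planar graphs, \emph{J. Combin. Theory Ser. B} 93 (2005), 187--205.

\bibitem[Q]{Qu} D. Quillen, Homotopy properties of the poset of nontrivial $p$-subgroups of a group, \emph{Adv. Math.} 28 (1978), 101--128.

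\bibitem[S]{Si} A. Siffert, New homogeneous Einstein metrics from detection, arXiv:2609.03593.

\bibitem[WZ1]{WZ1} M. Wang, W. Ziller, On normal homogeneous Einstein manifolds, \emph{Ann. Sci. \'Ecole Norm. Sup.} 18 (1985), 563--633.

\bibitem[WZ2]{WZ2} M. Wang, W. Ziller, Existence and non-existence of homogeneous Einstein metrics, \emph{Invent. Math.} 84 (1986), 177--194.

\end{thebibliography}

\end{document}
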